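\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{\Large Spanning Space without Triangulating It:\\
Minimum Spanning Trees and Nearest Neighbors\\
in Three Dimensions in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Euclidean minimum spanning tree of $n$ points in $\R^3$ can be
found in $O(n^{1+\eps})$ time, for every fixed $\eps>0$. Within the same time
and space, the points can be preprocessed for exact nearest neighbor queries
in $O(n^\eps)$ time. Both algorithms are deterministic and run on a real RAM,
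with no assumption on the spread or the precision of the input. The previous
bounds were $O(n^{4/3})$ for the tree, an exponent that dates from 1991, and
about $\sqrt n$ per query with near-linear space. Our main tool is a covering
theorem for points and halfspaces in $\R^4$, which fails in $\R^5$.

As corollaries, we obtain almost linear algorithms for bichromatic closest
pairs, farthest neighbors and Hausdorff distances in $\R^3$. We also show that
a convex $4$-polytope with $N$ vertices and facets in total has
$O(N^{1+\eps})$ faces.
\end{abstract}

\section{Introduction}

Two of the first questions studied in computational geometry were how to find
the \emph{Euclidean minimum spanning tree} (EMST) of a point set, and how to
preprocess the set for \emph{nearest neighbor queries}~\cite{SH75}. In the
plane, a single structure answers both. The Delaunay triangulation has linear
size, it contains the EMST, and its dual supports nearest neighbor search.
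L\"offler and Mulzer~\cite{LM12} proved that this structure can be obtained
from a compressed quadtree in deterministic linear time. The heart of their
algorithm computes the EMST by way of \emph{bichromatic closest pair}
problems, which ask for the shortest segment between a red and a blue point
set. They end by asking what can be done in dimension $d\ge3$.

The difficulty starts at $d=3$. There the Delaunay triangulation may have
quadratic size, so even output-sensitive algorithms~\cite{CSY97,MS12} are too
slow in the worst case. The reduction from the EMST to bichromatic closest
pairs still works~\cite{AESW91,CK93,KLN99}, but no near-linear algorithm was
known for the latter. Yao~\cite{Yao82} found the EMST in $\R^3$ in time
$O((n\log n)^{1.8})$. Agarwal, Edelsbrunner, Schwarzkopf and
Welzl~\cite{AESW91} improved this to $O((n\log n)^{4/3})$ expected time, and
Chan and Zheng~\cite{CZ22} removed the logarithms. Whether the EMST can be
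found in close to $n\log n$ time is Problem~5 in the list of Mitchell and
O'Rourke~\cite{MO01}. For nearest neighbors in $\R^3$, logarithmic query time
is possible with about $n^2$ space~\cite{Cla88}. With space $S$ between $n$ and
$n^2$, the known query time is about $n/\sqrt S$~\cite{AM93,Mat92b}.

Both problems reduce to halfspace emptiness queries in $\R^4$.
Erickson~\cite{Eri95,Eri00} showed that in $\R^5$ such queries are as hard as
detecting point--line incidences, and he proved polynomial lower bounds for
them in a restricted model. Dimension four remained open. Here, we show that it
behaves like dimension three, up to a factor $n^\eps$.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. A set $P$ of $n$ points in $\R^4$ can be preprocessed in
$O(n^{1+\eps})$ time and space so that, given a linear function $\varphi$, we
can find a point of $P$ that minimizes $\varphi$ in $O(n^\eps)$ time.
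\end{theorem}

All our algorithms are deterministic and use a real RAM without the floor
function. The hidden constants depend on $\eps$, and they are very large.

A partition tree~\cite{Mat92a} splits the points into $r$ groups, and a query
has to descend into polynomially many of them. We prove that these groups can
always be bundled into $O(r^\eps)$ small \emph{containers}, taken from a fixed
supply of total size $O(r^{1+\eps})$. Shallow cuttings~\cite{Mat92b} give
containers of which each query needs only one, but in $\R^4$ their total size
is far from linear.

Our containers exist because points and shallow halfspaces in $\R^4$ cannot
form a good small-set expander. To see this, we view the points as moving
vertically in $\R^3$ at constant speeds, and a halfspace as a plane that is
present for a single instant. We project a few random points of a halfspace to
the horizontal plane. If the projections tend to be far from collinear, then
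each point can find the times of its halfspaces by a binary search with few
wrong comparisons. Its halfspaces are thus concentrated in few time intervals,
which rules out expansion. Otherwise, the projections line up along segments.
Expansion forces many of these segments to cross, and we find two of them
whose vertical order changes twice. This cannot happen at constant speeds.

Several ingredients come from other settings. Passing to an expander by
maximizing a density is in the spirit of Koml\'os and Szemer\'edi~\cite{KS96}.
The link between crossings and separators is classical~\cite{FP08,PSS96}, and
so is the counting bound for binary search with errors~\cite{RMKWS80}. Our case
distinction recalls the same-type lemma~\cite{BV98} and the broad--narrow
method~\cite{BG11}. Chan and Har-Peled~\cite{CH23} used shallow cuttings to
bound incidences with halfspaces.

\subsection{Applications}

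By the standard lifting map, Theorem~\ref{thm:main} answers nearest and
farthest neighbor queries in $\R^3$ in $O(n^\eps)$ time. It follows that the
EMST, the maximum spanning tree, the bichromatic closest pair and the Hausdorff
distance for $n$ points in $\R^3$ can all be computed in $O(n^{1+\eps})$ time.

The covering theorem also has combinatorial consequences. If the containment
graph of $n$ points and $n$ halfspaces in $\R^4$ has no $K_{s,s}$, for a fixed
$s$, then it has $O(n^{1+\eps})$ edges. The previous bound was
$O(n^{4/3})$~\cite{CH23,ES91}. In particular, the \emph{fatness}
$(f_1+f_2)/(f_0+f_3)$ of a convex $4$-polytope grows more slowly than every
power of its size. Here $f_i$ is the number of $i$-faces. For cellular
$3$-spheres, by contrast, the fatness can grow polynomially~\cite{EKZ03}.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} sets up the moving points and states the two known
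theorems that we use. Section~\ref{sec:geom} contains three geometric lemmas.
The main work is in Section~\ref{sec:expand}, where we rule out expansion. In
Section~\ref{sec:ds}, we derive the covering theorem and
Theorem~\ref{thm:main}, and Section~\ref{sec:appl} gives the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Halfspaces and Moving Points}

Let $P$ be a finite set of points in $\R^4$, possibly with repetitions, and let
$H$ be a finite set of halfspaces. An \emph{incidence} is a pair
$(p,h)\in P\times H$ with $p\in h$. Without changing the incidences, we can
move the halfspaces slightly so that no bounding hyperplane is vertical or
contains a point of $P$. Hence it does not matter whether they are open or
closed.

Write $p=(x_p,y_p,u_p,v_p)$, and call $\bar p=(x_p,y_p)$ the \emph{shadow} of
$p$. A \emph{lower} halfspace $h$ consists of the points at which
\[
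  \psi_h(p):=v_p-t_hu_p-g_h(\bar p)
\]
is negative, where $t_h\in\R$ and $g_h$ is an affine function on $\R^2$. We
call $t_h$ the \emph{time} of $h$. One can think of $p$ as a point above
$\bar p$ whose height at time $t$ is $v_p-tu_p$. Then $p\in h$ if $p$ is below
the plane $g_h$ at time $t_h$.

In Sections~\ref{sec:geom} and~\ref{sec:expand}, all halfspaces are lower
halfspaces, and we assume \emph{general position}: the shadows are distinct, no
three of them are collinear, the times are distinct, and $\psi_h(p)\ne0$ for
all $p$ and $h$. A small perturbation achieves this and preserves the
incidences. When we speak of segments, lines or triangles spanned by points of
$P$, we mean those spanned by their shadows.

\begin{observation}\label{obs:affine}
\begin{enumerate}[(i)]
\item If $t_{h_2}=\alpha t_{h_1}+\beta t_{h_3}$ and $\alpha+\beta=1$, then there
is an affine function $D$ on $\R^2$ with
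$D(\bar p)=\alpha\psi_{h_1}(p)+\beta\psi_{h_3}(p)-\psi_{h_2}(p)$ for all $p$.
\item If $\sum_i\lambda_i=0$ and $\sum_i\lambda_i\bar p_i=0$, then there is an
affine function $f$ on $\R$ with $f(t_h)=\sum_i\lambda_i\psi_h(p_i)$ for all $h$.
\end{enumerate}
\end{observation}

\begin{proof}
In (i), the terms with $u_p$ and $v_p$ cancel. In (ii), the terms with $g_h$
cancel.
\end{proof}

\subsection{Partitions and Separators}

A hyperplane \emph{crosses} a set if the set has points strictly on both sides
of it. Simplices may be unbounded or of lower dimension.

\begin{theorem}[Matou\v sek~\cite{Mat92a}]\label{thm:partition}
There is a constant $c_1$ such that the following holds for every fixed integer
$r\ge2$. Given $n\ge2r$ points in $\R^4$, we can find in deterministic $O(n)$
time a partition into at most $r$ non-empty classes $P_i$ of size at most
$3n/r$, and simplices $\Delta_i\supseteq P_i$, such that every hyperplane
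crosses at most $c_1r^{3/4}$ of the simplices.\qed
\end{theorem}

The second theorem is a special case of the separator theorem for string
graphs. Repeated segments and single points are allowed.

\begin{theorem}[Lee~\cite{Lee17}]\label{thm:separator}
There is a constant $c_2$ such that the following holds. From any $N\ge2$
closed segments in the plane with $X$ intersecting pairs, we can remove at most
$c_2\sqrt X$ segments so that every connected component of the remaining
intersection graph has at most $2N/3$ segments.\qed
\end{theorem}

\section{More on Moving Points}\label{sec:geom}

We call a sequence $X_1,\dots,X_k$ of convex sets in the plane
\emph{scattered} if no line meets three of them. The first lemma will let a
point guess, from two reference halfspaces, whether a halfspace that contains
it is early or late.

\begin{lem}\label{lem:pivot}
Let $X_1,\dots,X_k$ be scattered, and let $t_{h_2}$ lie strictly between
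$t_{h_1}$ and $t_{h_3}$. Suppose that every $X_i$ contains the shadow of a point
in $h_2\setminus(h_1\cup h_3)$. Then for all but at most two indices $i$, every
$p\in h_1\setminus h_2$ with $\bar p\in X_i$ satisfies
$\psi_{h_2}(p)<\psi_{h_3}(p)$.
\end{lem}

\begin{proof}
Take $D$ as in Observation~\ref{obs:affine}(i), with $0<\alpha,\beta<1$. By
assumption, $D$ is positive somewhere in each $X_i$. Its zero set is a line or
empty, so $D$ is positive on the whole of $X_i$ for all but at most two $i$.
For such an $i$ and for $p$ as in the statement,
$\beta\psi_{h_3}(p)>\psi_{h_2}(p)-\alpha\psi_{h_1}(p)>\psi_{h_2}(p)>0$.
As $\beta<1$, the lemma follows.
\end{proof}

The second lemma says that a point which is low at two times stays low in
between.

\begin{lem}\label{lem:convex}
Let $c\in h^-\cap h^+$, and let $\bar c=\sum_i\lambda_i\bar p_i$ be a convex
combination, where no $p_i$ lies in $h^-\cup h^+$. Then
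$\psi_h(c)<\sum_i\lambda_i\psi_h(p_i)$ for every $h$ with
$t_{h^-}\le t_h\le t_{h^+}$.
\end{lem}

\begin{proof}
By Observation~\ref{obs:affine}(ii), $\psi_h(c)-\sum_i\lambda_i\psi_h(p_i)$ is an
affine function of $t_h$. It is negative for $h=h^-$ and for $h=h^+$.
\end{proof}

The last lemma describes the configuration that will give the final
contradiction. A long segment $qs$ crosses the line through one side of a
triangle and ends in the opposite corner. Inside the triangle, it is crossed by
a short segment $cc'$.

\begin{lem}\label{lem:forbidden}
Let $t_{h_1}<t_{h_2}<t_{h_3}$, and let $c,c'\in h_1$, $q,s\in h_2$, and
$a,a'\in h_3$. The following conditions cannot all hold:
\begin{enumerate}[(i)]
\item $q,s\notin h_1\cup h_3$ and $c,c'\notin h_2$;
\item the segments $cc'$ and $qs$ intersect;
\item the line $aa'$ strictly separates $q$ from $s$, and the triangle $aa's$
contains $\bar c$ and $\bar c'$;
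\item each of $c,c'$ lies in two halfspaces that contain none of $a,a',s$ and
whose times enclose $t_{h_3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose they do, and let
$o=(1-\lambda)\bar q+\lambda\bar s=(1-\beta)\bar c+\beta\bar c'$ be a point on both
segments. By Observation~\ref{obs:affine}(ii), there is an affine function $f$
with
\[
 f(t_h)=(1-\lambda)\psi_h(q)+\lambda\psi_h(s)-(1-\beta)\psi_h(c)-\beta\psi_h(c').
\]
Condition (i) gives $f(t_{h_1})>0$ and $f(t_{h_2})<0$.

Let $\omega$ be the affine function that vanishes on the line $aa'$ and has
$\omega(\bar s)=1$. Then $\omega(\bar q)<0$, so $\omega(o)\le\lambda$. When we
write $\bar c$ as a convex combination of $\bar a,\bar a',\bar s$, the
coefficient of $\bar s$ is $\omega(\bar c)$. Since $a,a'\in h_3$,
Lemma~\ref{lem:convex} yields $\psi_{h_3}(c)<\omega(\bar c)\psi_{h_3}(s)$, and
likewise for $c'$. As $\psi_{h_3}(q)$ and $\psi_{h_3}(s)$ are positive,
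\[
 (1-\beta)\psi_{h_3}(c)+\beta\psi_{h_3}(c')<\omega(o)\psi_{h_3}(s)
 \le(1-\lambda)\psi_{h_3}(q)+\lambda\psi_{h_3}(s).
\]
Thus $f(t_{h_3})>0$. But an affine function cannot change its sign twice.
\end{proof}

\section{Shallow Halfspaces Do Not Expand}\label{sec:expand}

Consider a probability distribution on the incidences between $P$ and $H$, and
let $(p,h)$ be drawn from it. Let $\mu$ be the distribution of $p$ and $\nu$ the
distribution of $h$. For a halfspace $h$, we write $\mu(h)$ for $\mu(P\cap h)$.
Given $\gamma\in(0,1)$, set $\Gamma:=\gamma^{-3}$. We call the distribution
\emph{$\gamma$-expanding} if all $A\subseteq P$ and $B\subseteq H$ satisfy
\begin{equation}\label{eq:expand}
 \Pr[p\in A,\ h\in B]\le
 \Gamma\,\bigl(\mu(A)+\nu(B)\bigr)\,\bigl(\mu(A)\,\nu(B)\bigr)^{\gamma}.
\end{equation}
This section is devoted to the following theorem.

\begin{theorem}\label{thm:expand}
For every $\gamma\in(0,1)$ there is a $\delta>0$ such that for all $P$ and $H$
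and every $\gamma$-expanding distribution on their incidences, some $h\in H$
has $\mu(h)\ge\delta$.
\end{theorem}

We fix $\gamma$ and a $\gamma$-expanding distribution with $\mu(h)<\delta$ for
all $h\in H$, and we derive a contradiction for small $\delta$. A
\emph{constant} is a positive number that depends only on $\gamma$ and on
constants chosen earlier. The value of $\delta$ is chosen last, and $o(1)$
denotes a quantity that tends to zero with $\delta$, uniformly in $P$, $H$ and
the distribution. We discard all points and halfspaces of probability zero.
Every single point and every single halfspace has probability less than
$\delta$, because $\mu(\{p\})\le\mu(h)$ for $p\in h$, and
$\nu(\{h\})\le\mu(h)$.

\subsection{Samples}

Fix an integer $k\ge8$ with $\mathrm H_2(4/k)\le\gamma/2$, where $\mathrm H_2$
is the binary entropy function. A \emph{sample} $(h;p_1,\dots,p_k)$ consists of
a halfspace $h$ drawn from $\nu$ and of $k$ points drawn independently from the
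conditional distribution $\mu_h$ of $p$ given $h$. Each pair $(p_i,h)$ has the
original distribution. In particular, a halfspace of $H$ that is chosen
independently of the sample contains $p_i$ with probability less than $\delta$.
We use (\ref{eq:expand}) only through the next lemma.

\begin{lem}\label{lem:spread}
Let $0<\kappa\le1$ and $\ell\ge1$.
\begin{enumerate}[(i)]
\item Let $B_1,B_2,\ldots\subseteq H$ be disjoint with $\nu(B_j)\le\kappa$, and
give every point a list of at most $\ell$ indices. The probability that
$h\in B_j$ for some $j$ on the list of $p_1$ is at most
$2\Gamma\ell\kappa^\gamma$.
\item Let $A_1,A_2,\ldots\subseteq P$ satisfy $\mu(A_j)\le\kappa$, with no point
in more than two of them. The probability that some $A_j$ contains both $p_1$
and $p_2$ is at most $6\Gamma\kappa^{\gamma/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let $A_j$ be the set of points whose list contains $j$. Summing
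(\ref{eq:expand}) over $j$ gives the bound $\Gamma(\ell+1)\kappa^\gamma$.

For (ii), let $\tau=\kappa^{\gamma/2}$ and $B_j=\{h\mid\mu_h(A_j)\ge\tau\}$. Since
$\sum_j\mu_h(A_j)\le2$, every halfspace is in at most $2/\tau$ of the sets
$B_j$. By (\ref{eq:expand}), the probability that $p_1\in A_j$ and $h\in B_j$
for some $j$ is at most $\Gamma(2+2/\tau)\tau^2\le4\Gamma\tau$. For a given $h$,
the indices $j$ with $h\notin B_j$ contribute at most
$\sum_j\tau\mu_h(A_j)\le2\tau$.
\end{proof}

\subsection{Segments Must Cross}

Two segments \emph{cross} if they intersect and their four endpoints are
distinct.

\begin{lem}\label{lem:cross}
For every constant $\theta$ there is a constant $\chi(\theta)$ such that the
following holds for small $\delta$. Let $\cE$ be a set of samples of probability
at least $\theta$, and let $i\ne j$. Draw two independent samples
$(h;p_1,\dots,p_k)$ and $(h';p'_1,\dots,p'_k)$. With probability at least
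$\chi(\theta)$, both are in $\cE$, we have $t_h<t_{h'}$, and $p_ip_j$ crosses
$p'_ip'_j$.
\end{lem}

\begin{proof}
Let $\xi$ be the probability that both samples are in $\cE$ and that the two
closed segments intersect. We first bound $\xi$ from below. Choose a constant
$\kappa<1$ with $\sqrt\kappa+6\Gamma\kappa^{\gamma/4}\le\theta/2$, and let $N$ be a
large integer. For every $(p,p')\in P^2$, take
$\lfloor N\Pr[\cE,\,p_i=p,\,p_j=p']\rfloor$ copies of the segment $pp'$. This
gives between $\theta N-|P|^2$ and $N$ segments, with at most $\xi N^2$
intersecting pairs.

We proceed in rounds. In each round, we apply Theorem~\ref{thm:separator} to
every connected component with more than $\kappa N$ segments. There are at most
$1/\kappa$ such components per round, and after
$R=\lceil\log_{3/2}(1/\kappa)\rceil$ rounds none is left. Thus, we remove at most
$c_2R\sqrt\xi\,N/\kappa$ segments.

The remaining components have pairwise disjoint sets of endpoints. Fewer than
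$1/\sqrt\kappa$ of these sets have $\mu$-measure above $\sqrt\kappa$, and their
components contain at most $\sqrt\kappa N$ segments. By
Lemma~\ref{lem:spread}(ii), the other components contain at most
$6\Gamma\kappa^{\gamma/4}N$ segments. Letting $N\to\infty$, we get
$\theta\le c_2R\sqrt\xi/\kappa+\theta/2$. Hence
$\xi\ge\xi_0:=(\theta\kappa/2c_2R)^2$.

The probability that $h=h'$ or that the segments share an endpoint is at most
$5\delta$. In all other cases, intersecting segments cross, by general
position. By symmetry between the samples, we can take $\chi(\theta)=\xi_0/4$.
\end{proof}

\subsection{Samples Are Nearly Collinear}

\begin{lem}\label{lem:scatter}
For every constant $\theta$, the following holds for small $\delta$. If
$X_1,\dots,X_k$ are scattered, then a sample satisfies $\bar p_i\in X_i$ for all
$i$ with probability less than $\theta$.
\end{lem}

\begin{proof}
Call this event $\cE$, and suppose that $\Pr[\cE]\ge\theta$. Choose a constant
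integer $L$ with
\begin{equation}\label{eq:L}
 2\Gamma\cdot2^{\gamma L/2}\cdot2^{\gamma(1-L)}<\theta/32.
\end{equation}
Since single halfspaces have probability less than $\delta$, we can cut the
time axis into $3\cdot2^L$ intervals such that each interval $I$ has
$\Pr[\cE,\,t_h\in I]\ge\theta/2^{L+2}$. From left to right, we name them
$I_1^-,I_1,I_1^+,I_2^-,I_2,I_2^+,\dots$

\paragraph{The pivots.}
For each interval $I_j^\pm$, independently draw a sample conditioned on $\cE$
and on $t_h\in I_j^\pm$. We call these samples the \emph{pivots}. Two samples
\emph{clash} if a point of one lies in the halfspace of the other. Two
independent unconditioned samples clash with probability at most $2k\delta$.
There are constantly many pivots, and each is conditioned on an event of at
least constant probability. Hence the expected number of clashing pairs of
pivots is $o(1)$, and so is the probability that a fresh sample clashes with a
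pivot. By averaging, we can fix the pivots so that no two of them clash and a
fresh sample clashes with one of them with probability $o(1)$.

\paragraph{The search.}
Take a complete binary tree with leaves $1,\dots,2^L$. Consider an inner node
whose left subtree ends with leaf $j$. Let $h^l$ and $h^r$ be the halfspaces of
the pivots for $I_j^+$ and $I_{j+1}^-$. At this node, a point $p$ \emph{votes
left} if $\psi_{h^l}(p)<\psi_{h^r}(p)$, and it \emph{votes right} otherwise. The
\emph{list} of $p$ consists of the leaves whose path from the root goes against
the vote of $p$ at no more than $4L/k$ nodes. Its size is at most
\[
 \sum_{i\le4L/k}\binom Li\le2^{\mathrm H_2(4/k)L}\le2^{\gamma L/2}.
\]

Now let $(h;p_1,\dots,p_k)$ be a sample in $\cE$ that has $t_h\in I_j$ and
clashes with no pivot. Consider a node on the path to leaf $j$. If the path
turns left, then $t_h<t_{h^l}<t_{h^r}$. By Lemma~\ref{lem:pivot} with
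$(h_1,h_2,h_3)=(h,h^l,h^r)$, all but at most two of the $p_i$ vote left. If the
path turns right, the lemma with $(h,h^r,h^l)$ shows that all but at most two
of them vote right. Altogether, at most $2L$ votes go against the path, so $j$
is on the list of $p_i$ for at least half of the indices $i$.

\paragraph{The count.}
Call $j$ \emph{light} if $\Pr[t_h\in I_j]\le2^{1-L}$. At least half of all $j$
are light. Thus, with probability at least $\theta/8-o(1)$, a sample is in
$\cE$, clashes with no pivot, and has $t_h\in I_j$ for a light $j$. It follows
that for some $i$, with probability at least $\theta/16-o(1)$, we have
$t_h\in I_j$ for a light $j$ on the list of $p_i$. By
Lemma~\ref{lem:spread}(i) and (\ref{eq:L}), this probability is less than
$\theta/32$, a contradiction.
\end{proof}

We now define what it means for three points to be nearly collinear. Since the
input may have any spread, the definition uses probabilities instead of
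distances. A \emph{test line} is chosen as follows. With probability $1/2$, it
is the line through $p_1$ and $p_2$ of a sample. Otherwise, it is the line
through two points drawn independently from $\mu$. If the two points coincide,
we get no line. A line \emph{cuts $p$ off from $q$ and $s$} if $\bar p$ lies
strictly on one side of it and $\bar q,\bar s$ lie strictly on the other. A
triple $(q,p,s)$ is \emph{$\eta$-flat} if a test line cuts $p$ off from $q$ and
$s$ with probability at most $\eta$. For such a triple, each of the two kinds
of test line does so with probability at most $2\eta$.

\begin{lem}\label{lem:flat}
For every constant $\eta$ and small $\delta$, the triple $(p_1,p_2,p_3)$ of a
sample is $\eta$-flat with probability at least $1/(2k^3)$.
\end{lem}

\begin{proof}
Choose a constant $N$ with $k^3(1-\eta)^N\le1/4$, and draw $N$ independent test
lines. Grouping the points of the plane by their position relative to each
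line gives at most $3^N$ convex cells.

Consider a sample in which no triple $(p_i,p_j,p_l)$ with distinct indices is
$\eta$-flat. With probability at least $3/4$, for every such triple one of the
lines cuts $p_j$ off from $p_i$ and $p_l$. In this case, the cells that contain
$\bar p_1,\dots,\bar p_k$ are scattered. Indeed, if a line met three of them,
then the middle one along this line could not be separated from the other two.

For any fixed lines, there are at most $3^{Nk}$ sequences of $k$ cells. By
Lemma~\ref{lem:scatter}, the probability that a sample lies in a scattered
sequence is $o(1)$. Hence a sample has an $\eta$-flat triple with probability
$1-o(1)$. The lemma follows, as the fewer than $k^3$ triples all have the same
distribution.
\end{proof}

It is important that the bound in Lemma~\ref{lem:flat} does not depend on
$\eta$.

\subsection{Finishing Up}

We now use flat triples to find the configuration of Lemma~\ref{lem:forbidden}.
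We write $q,p,s,p'$ for the first four points of a sample. The constants
$M,\theta_1,\chi_1,\sigma,\theta_2,\chi_2$ defined below depend only on $\gamma$.
In terms of them, we set
\begin{equation}\label{eq:eta}
 \eta:=\min\{\chi_1/(24\sigma),\ \chi_2/8\},
\end{equation}
and \emph{flat} means $\eta$-flat.

\paragraph{Step 1: Choosing a time window.}
For $c\in P$, let $h_c^-$ and $h_c^+$ be the earliest and the latest halfspace
in $H$ that contain $c$. Choose an integer $M\ge2$ with
$4\Gamma(2/M)^\gamma\le1/(4k^3)$. Cut the time axis into at most $M$ intervals,
the \emph{windows}, each of probability at most $2/M$. By
Lemma~\ref{lem:spread}(i), the halfspace $h$ of a sample falls into the same
window as $h_p^-$ or $h_p^+$ with probability at most $1/(4k^3)$. Otherwise,
the whole window of $h$ lies between the times of $h_p^-$ and $h_p^+$. By
Lemma~\ref{lem:flat}, there is thus a window $W$ for which the event
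\[
 \cE_1:\qquad (q,p,s)\text{ is flat},\qquad
 t_h\in W\subseteq[t_{h_p^-},t_{h_p^+}]
\]
has probability at least $\theta_1:=1/(4k^3M)$.

\paragraph{Step 2: Finding the triangle.}
Let $\chi_1:=\chi(\theta_1)$, and choose an integer $\sigma\ge12$ with
$6\Gamma(6/\sigma)^{\gamma/2}\le\chi_1/8$. For each $b\in P$, divide the plane
around $\bar b$ into at most $\sigma$ \emph{sectors}, by rays that avoid all
other shadows, so that each sector has $\mu$-measure between $1/\sigma$ and
$3/\sigma$. The point $b$ belongs to no sector. Two points are \emph{close at
$b$} if they lie in the same sector or in neighboring sectors. We apply
Lemma~\ref{lem:spread}(ii) to the unions of two neighboring sectors. It shows
that for every fixed $b$, the points $p$ and $s$ of a sample are close at $b$
with probability at most $\chi_1/8$.

Draw two independent samples. Denote the first by $(h;q,p,s,\dots)$ and the
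second by $(h_3;a,a',\dots)$. By Lemma~\ref{lem:cross}, with probability at
least $\chi_1$, both are in $\cE_1$, we have $t_h<t_{h_3}$, and $qp$ crosses
$aa'$. From these outcomes, we discard those in which one of the following
happens:
\begin{enumerate}[(a)]
\item $h_3$ contains one of $q,p,s$, or $h_p^-\cup h_p^+$ contains one of $a,a'$;
\item $p$ and $s$ are close at $a$ or at $a'$;
\item the line $aa'$ cuts $p$ off from $q$ and $s$;
\item for $b=a$ or $b=a'$, the set of points $w$ such that the line $bw$ cuts
$p$ off from $q$ and $s$ has $\mu$-measure at least $1/\sigma$.
\end{enumerate}
Since the samples are independent, (a) discards probability at most $7\delta$,
and (b) at most $\chi_1/4$. Since $(q,p,s)$ is flat in all outcomes under
consideration, (c) discards at most $2\eta$. For the same reason, and by
Markov's inequality, (d) discards at most $4\eta\sigma$. By (\ref{eq:eta}),
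probability at least $\chi_1/4$ remains.

\begin{claim}\label{clm:triangle}
In every remaining outcome, the line $aa'$ strictly separates $q$ from $s$, and
$\bar p$ lies in the triangle $aa's$.
\end{claim}

\begin{proof}
The line $aa'$ separates $q$ from $p$, and it does not pass through $\bar s$,
because $s\notin h_3$. As (c) does not occur, $s$ is on the same side as $p$.
This proves the first statement. Also, $s\ne p$, as (b) does not occur.

Suppose that $\bar p$ is outside the triangle. The segment from $q$ to $p$
enters the triangle through the side $aa'$, so it leaves through a side $bs$
with $b\in\{a,a'\}$. Hence the rays from $b$ to $q$, $s$ and $p$ appear in this
order, within an angle of less than $\pi$. For every point $w$ strictly inside
the convex angle $sbp$, the line $bw$ therefore cuts $p$ off from $q$ and $s$.
Since $p$ and $s$ are not close at $b$, this angle contains a whole sector.
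Thus (d) occurs, a contradiction.
\end{proof}

By averaging, we fix the second sample so that the remaining first samples have
probability at least $\chi_1/4$. From now on, $h_3$, $a$ and $a'$ are fixed, and
$t_{h_3}\in W$.

On each side of the line $aa'$, a point $z$ is described by the two angles
$\angle a'az$ and $\angle aa'z$. A point on the side of $s$ lies in the triangle
$aa's$ exactly if neither of its angles exceeds the corresponding angle of $s$.
The rays that bound the sectors at $a$ and $a'$ divide the range of each angle
into at most $\sigma+1$ intervals. Hence they divide the two sides into at most
$2(\sigma+1)^2$ cells. In a remaining outcome, $\bar p$ lies in the triangle,
and $p$ and $s$ are in different sectors both at $a$ and at $a'$. Thus, the
\emph{whole cell} of $p$ lies in the triangle.

Let $U$ be the cell that contains $\bar p$ most often. We conclude that with
probability at least $\theta_2:=\chi_1/(8(\sigma+1)^2)$, the tuple $(h,q,p,s)$ of
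a sample has the following properties, in which case we call it \emph{good}:
\begin{enumerate}[(G1)]
\item $(q,p,s)$ is flat, $t_h<t_{h_3}$, and
$t_h\in W\subseteq[t_{h_p^-},t_{h_p^+}]$;
\item $q,s\notin h_3$ and $a,a'\notin h_p^-\cup h_p^+$;
\item the line $aa'$ strictly separates $q$ from $s$, and $\bar p\in U$, and $U$
is contained in the triangle $aa's$.
\end{enumerate}

\paragraph{Step 3: Finding the short segment.}
Let $\cE_2$ be the event that $(h,q,p,s)$ and $(h,q,p',s)$ are both good. Given
$h$, $q$ and $s$, the points $p$ and $p'$ are independent and identically
distributed. Hence $\Pr[\cE_2]\ge\theta_2^2$, by the Cauchy--Schwarz inequality.
Let $\chi_2:=\chi(\theta_2^2)$.

We draw two new independent samples and apply Lemma~\ref{lem:cross} to the
segments between their second and fourth points. Let $h_1$ be the halfspace of
the first sample, and let $c,c'$ be its second and fourth point. Denote the
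second sample by $(h_2;q,p,s,p',\dots)$. With probability at least $\chi_2$, both
samples are in $\cE_2$, we have $t_{h_1}<t_{h_2}$, and $cc'$ crosses $pp'$. We
discard the outcomes in which one of the following happens:
\begin{enumerate}[(a)]\setcounter{enumi}{4}
\item one of $q,p,s,p'$ lies in one of $h_1,h_c^\pm,h_{c'}^\pm$, or one of $c,c'$
lies in $h_2$;
\item the line $cc'$ cuts $p$ or $p'$ off from $q$ and $s$.
\end{enumerate}
Here (e) discards probability at most $22\delta$. Since $(q,p,s)$ and
$(q,p',s)$ are flat, (f) discards at most $4\eta\le\chi_2/2$. So some outcome
remains, and we fix it.

\begin{claim}\label{clm:long}
The segments $cc'$ and $qs$ intersect.
\end{claim}

\begin{proof}
The line $cc'$ separates $p$ from $p'$. It contains neither $\bar q$ nor
$\bar s$, because $q,s\notin h_1$. If $q$ and $s$ were on the same side, it would
cut one of $p,p'$ off from them. Hence it meets the segment $qs$ in a point $o$.
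Let $o'$ be the point where $cc'$ crosses $pp'$.

If $o$ is not on the segment $cc'$, then one endpoint, say $\bar c$, lies between
$o'$ and $o$. So $\bar c$ is a convex combination of
$\bar q,\bar p,\bar s,\bar p'$. These four points belong to $h_2$ and avoid
$h_c^-\cup h_c^+$, and $t_{h_2}\in W\subseteq[t_{h_c^-},t_{h_c^+}]$ by (G1).
Lemma~\ref{lem:convex} gives $\psi_{h_2}(c)<0$, which is excluded by (e).
\end{proof}

\paragraph{Putting it together.}
We check the conditions of Lemma~\ref{lem:forbidden}. We have
$t_{h_1}<t_{h_2}<t_{h_3}$. Condition (i) follows from (G2) for the second sample
and the absence of (e). Condition (ii) is Claim~\ref{clm:long}. For (iii), we use
(G3) for both samples: $\bar c$ and $\bar c'$ lie in $U$, and $U$ lies in the
triangle $aa's$. For (iv), we take the halfspaces $h_c^\pm$ and $h_{c'}^\pm$. By
(G1) and (G2) for the first sample, their times enclose $W$ and they avoid $a$
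and $a'$. They avoid $s$ because (e) does not occur. This contradicts
Lemma~\ref{lem:forbidden} and proves Theorem~\ref{thm:expand}.\qed

\section{From Non-Expansion to a Search Structure}\label{sec:ds}

\subsection{Covering the Incidences}

\begin{theorem}\label{thm:cover}
Fix $\eps>0$. Let $P$ be a set of $n$ points and $H$ a set of $m$ halfspaces in
$\R^4$. There are sets $I_j\subseteq P$ and $J_j\subseteq H$, for
$j=1,2,\dots$, such that
\begin{enumerate}[(i)]
\item every incidence lies in some $I_j\times J_j$;
\item every $I_j$ is contained in a halfspace $h_j\in J_j$; and
\item $\sum_j|I_j|=O(n\,(nm)^\eps)$ and $\sum_j|J_j|=O(m\,(nm)^\eps)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat lower and upper halfspaces separately, the latter by reflection. So we
may assume that all halfspaces are lower halfspaces, that general position
holds, and that $\eps<1$. Let $\gamma=\eps/2$, and take $\delta$ from
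Theorem~\ref{thm:expand}.

We choose the pairs $(I_j,J_j)$ greedily. Let $E\neq\emptyset$ be the set of
incidences not yet covered. For non-empty $I\subseteq P$ and $J\subseteq H$, let
$e(I,J)=|E\cap(I\times J)|$ and $\operatorname{cost}(I,J)=|I|/n+|J|/m$. Choose
$(I,J)$ to maximize
\[
 \frac{e(I,J)}{\operatorname{cost}(I,J)\cdot(|I|\,|J|)^\gamma}.
\]
Comparing with $(P,H)$, we get
\begin{equation}\label{eq:greedy}
 e(I,J)\ge\frac{|E|}{2(nm)^\gamma}\operatorname{cost}(I,J).
\end{equation}

Let $(p,h)$ be uniformly distributed in $E\cap(I\times J)$. We show that this
distribution is $\gamma$-expanding. Let $A\subseteq I$ and $B\subseteq J$, and
write $\alpha=|A|/|I|$ and $\beta=|B|/|J|$. By maximality,
\[
 \Pr[p\in A,\ h\in B]\le
 \frac{\operatorname{cost}(A,B)}{\operatorname{cost}(I,J)}(\alpha\beta)^\gamma
 \le\max\{\alpha,\beta\}\,(\alpha\beta)^\gamma.
\]
The same inequality for $I\setminus A$ and $J$ gives
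$1-\mu(A)\le(1-\alpha)^\gamma\le1-\gamma\alpha$. Thus
$\alpha\le\mu(A)/\gamma$, and similarly $\beta\le\nu(B)/\gamma$. Substituting these
bounds yields (\ref{eq:expand}), since $\gamma^{-1-2\gamma}\le\Gamma$.

By Theorem~\ref{thm:expand}, some $h_j\in J$ has $\mu(h_j)\ge\delta$. We set
$I_j=I\cap h_j$ and $J_j=J$. Then $e(I_j,J_j)\ge\delta\,e(I,J)$, so
(\ref{eq:greedy}) gives
\[
 \operatorname{cost}(I_j,J_j)\le\frac{2(nm)^\gamma}{\delta}\cdot
 \frac{e(I_j,J_j)}{|E|}.
\]
We remove the covered incidences from $E$ and repeat. Over the whole process,
the fractions $e(I_j,J_j)/|E|$ sum to at most $1+\frac12+\dots+\frac1{nm}$. The
total cost is therefore $O((nm)^\eps)$, which proves (iii).
\end{proof}

The following corollary provides for all shallow halfspaces at once.

\begin{cor}\label{cor:containers}
For every $\eps>0$ there is a constant $c_\eps$ such that the following holds.
Let $V$ be a set of $n$ points in $\R^4$, and let $K\ge1$. There is a family of
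\emph{containers} $C\subseteq V$, each of size at most $K$ and of total size at
most $c_\eps n^{1+\eps}$, such that for every halfspace $h$ with $|h\cap V|\le K$,
the set $h\cap V$ is covered by at most $c_\eps n^\eps$ containers.
\end{cor}

\begin{proof}
Halfspaces cut only $O(n^4)$ different subsets out of $V$. Let $H$ contain one
halfspace for each such subset of size at most $K$. We apply
Theorem~\ref{thm:cover} with exponent $\eps/10$ and make every $I_j$ a container.
By (ii), the containers have size at most $K$. By (iii), their total size is
$O(n^{1+\eps/2})$, and at least half of the halfspaces appear in only
$O(n^{\eps/2})$ sets $J_j$. By (i), each of these halfspaces is covered by the
corresponding sets $I_j$. We remove them from $H$ and repeat. After $O(\log n)$
rounds, $H$ is empty.
\end{proof}

\subsection{The Data Structure}

We can now prove Theorem~\ref{thm:main}. We need Corollary~\ref{cor:containers}
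only for sets of constant size, so it does no harm that we have not given an
efficient way to find the containers. Let $\gamma=\eps/10$, and let $r$ be a
large constant that we fix below.

\paragraph{Building a node.}
The structure is a tree. A node for a set $Q$ with fewer than $2r$ points is a
leaf and stores $Q$. Otherwise, we apply Theorem~\ref{thm:partition} to $Q$. For
each class $Q_i$, we store one \emph{representative} point. We also compute the
intersection $Z_i$ of the closure of $\Delta_i$ with the bounding box of $Q$.
This is a polytope that contains $Q_i$ and has at most $c_3$ vertices, for an
absolute constant $c_3$. Let $V$ be the set of all these vertices, with one copy
for each polytope, so that $|V|\le c_3r$.

Let $K=c_1c_3r^{3/4}$. We list the subsets of $V$ of size at most $K$ that are cut
out by halfspaces. By exhaustive search, we find non-empty containers as in
Corollary~\ref{cor:containers}, with exponent $\gamma$, and we store a cover for
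each listed subset. As $r$ is constant, this takes constant time. Finally, for
each container $C$, we recursively build a child for the set
\[
 Q_C:=\bigcup\{Q_i\mid Z_i\text{ has a vertex in }C\}.
\]
Apart from the recursive calls, the node takes $O(|Q|)$ time.

\paragraph{Answering a query.}
At a leaf, we inspect all points. At an inner node, let $z_0$ be the smallest
value of $\varphi$ on the representatives, and let $h=\{\varphi<z_0\}$.

\begin{claim}\label{clm:shallow}
We have $|h\cap V|\le K$.
\end{claim}

\begin{proof}
Choose $z<z_0$ larger than all values of $\varphi$ on $h\cap V$. If $Z_i$ has a
vertex in $h$, then this vertex and the representative of $Q_i$ lie strictly on
opposite sides of the hyperplane $\{\varphi=z\}$. So this hyperplane crosses
$\Delta_i$, which happens for at most $c_1r^{3/4}$ indices $i$.
\end{proof}

We look up the stored cover of $h\cap V$ and query the children for its
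containers. We return the best point among their answers and the
representatives. This is correct: if some $p\in Q_i$ is better than all
representatives, then $p\in h$, so $Z_i$ has a vertex in $h$. This vertex lies in
a container $C$ of the cover, and then $p\in Q_C$.

\paragraph{Analysis.}
We have $|Q_C|\le3|C|\,|Q|/r$. Therefore, if $r$ is large enough,
\[
 |Q_C|\le\frac{3K}{r}|Q|\le\frac{|Q|}{r^{1/5}},\qquad
 \sum_C|Q_C|\le\frac{3c_\gamma(c_3r)^{1+\gamma}}{r}|Q|\le r^{2\gamma}|Q|,
\]
and a query descends into at most $c_\gamma(c_3r)^\gamma\le r^{2\gamma}$ children.
By the first bound, every depth $i$ in the tree satisfies $r^i\le n^5$. The sets
at depth $i$ have total size at most $r^{2\gamma i}n$, and a query visits at most
$r^{2\gamma i}$ nodes there, spending constant time in each. Summing the
geometric series, we obtain $O(n^{1+10\gamma})$ preprocessing time and space, and
$O(n^{10\gamma})$ query time. This proves Theorem~\ref{thm:main}.\qed

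\section{Applications}\label{sec:appl}

Throughout this section, $\eps>0$ is fixed but arbitrary. We begin with the
post office problem.

\begin{cor}\label{cor:nn}
A set of $n$ points in $\R^3$ can be preprocessed in $O(n^{1+\eps})$ time and
space so that the nearest and the farthest neighbor of a query point can be
found in $O(n^\eps)$ time.
\end{cor}

\begin{proof}
Lift every point $p$ to $(p,|p|^2)\in\R^4$. For a query $q$, the quantity
$|p-q|^2-|q|^2=|p|^2-2\langle p,q\rangle$ is a linear function of the lifted
point. Apply Theorem~\ref{thm:main} to this function or to its negative.
\end{proof}

With $n$ queries, we can find the bichromatic closest pair and the Hausdorff
distance of two $n$-point sets in $\R^3$, or the farthest neighbor of every
point of a set, in $O(n^{1+\eps})$ time. Spanning trees take only a little more
work.

\begin{cor}\label{cor:emst}
A Euclidean minimum spanning tree of $n$ points in $\R^3$ can be computed in
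deterministic $O(n^{1+\eps})$ time. The same holds for a maximum spanning tree.
\end{cor}

\begin{proof}
We run Bor\r{u}vka's algorithm~\cite{Tar83}. In each of its $O(\log n)$ rounds,
every component of the current forest selects a shortest outgoing edge. (If
there are ties, we skip selected edges that would close a cycle.) It suffices
to find, for every point, its nearest neighbor in a different component.

To do so, we split the components into two groups whose numbers of components
differ by at most one. For the points of each group, we build the structure of
Corollary~\ref{cor:nn} with exponent $\eps/2$, and we query it with the points of
the other group. Then we recurse in both groups. The recursion has depth
$O(\log n)$, and each level takes $O(n^{1+\eps/2})$ time. The total time is
$O(n^{1+\eps/2}\log^2n)$. For a maximum spanning tree, we use farthest
neighbors.
\end{proof}

Finally, we turn to the combinatorial consequences of Theorem~\ref{thm:cover}.

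\begin{cor}\label{cor:zaran}
Fix $s,s'\ge1$. Consider $n$ points and $m$ halfspaces in $\R^4$ such that no $s$
halfspaces have $s'$ of the points in common. Then there are
$O((n+m)^{1+\eps})$ incidences.
\end{cor}

\begin{proof}
We use induction on $s$, for all $\eps$ at once. For $s=1$, there are at most
$s'm$ incidences. For $s>1$, apply Theorem~\ref{thm:cover} with exponent
$\eps/4$, so that $\sum_j(|I_j|+|J_j|)=O((n+m)^{1+\eps/2})$. Since
$I_j\subseteq h_j$, no $s-1$ halfspaces of $J_j\setminus\{h_j\}$ have $s'$ points
of $I_j$ in common. By induction with exponent $\eps/2$, the set $I_j\times J_j$
contains $O((|I_j|+|J_j|)(n+m)^{\eps/2})$ incidences, including the $|I_j|$
incidences with $h_j$. Summing over $j$ gives the bound.
\end{proof}

\begin{cor}\label{cor:fat}
A convex $4$-polytope with $f_0$ vertices and $f_3$ facets has
$O((f_0+f_3)^{1+\eps})$ faces.
\end{cor}

\begin{proof}
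For each facet, take the closed halfspace that meets the polytope in just this
facet. Three facets share at most an edge, and hence at most two vertices. By
Corollary~\ref{cor:zaran}, there are $O((f_0+f_3)^{1+\eps})$ vertex--facet
incidences. By Euler's formula, the number of faces of each facet is linear in
its number of vertices.
\end{proof}

Dimension four is the limit for these bounds. As observed by
Erickson~\cite{Eri00}, the map $(x,y)\mapsto(x,y,x^2,xy,y^2)$ turns the condition
$(y-ax-b)^2\le0$ into a closed halfspace in $\R^5$. There are $n$ points and $n$
lines in the plane with $\Omega(n^{4/3})$ incidences, so
Corollary~\ref{cor:zaran} and Theorem~\ref{thm:cover} are both false in $\R^5$.

\section{Conclusions}

Minimum spanning trees and nearest neighbor queries are almost as easy in
$\R^3$ as in the plane, even though the Delaunay triangulation is not. Our
bounds do not reach the planar ones, and our proof gives no useful rate at
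which $\eps$ may tend to zero. Can the factors $n^\eps$ be replaced by
polylogarithmic ones? This would be a first step towards a full
three-dimensional version of the linear-time passage from quadtrees to EMSTs
in~\cite{LM12}. We also do not know whether the EMST in $\R^4$ can be found in
$O(n^{4/3-\eps})$ time for some $\eps>0$. Such an algorithm would have to use
more than the lifting to halfspaces in $\R^5$.

\end{document}
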